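# The conductor of a height zero character is determined locally

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a congruence that recovers the $p$-part of the conductor of a height zero character from the linear characters of a defect group. It implies, for all finite groups and all primes, the conjecture of Hung and Schaeffer Fry on defect normalizers and the conjecture of Navarro and Tiep on Sylow restrictions. It also completes the classification of the fields of values of characters of $p'$-degree and of height zero. For odd $p$ we prove the conjecture of Hung, Navarro and Tiep on characters of arbitrary degree.

## 1. Introduction

Fix a prime $p$ and a maximal ideal $\mathfrak p\ni p$ of the ring of algebraic integers. Let $\nu$ be the $p$-adic valuation, $\mathbb Q_n$ the $n$-th cyclotomic field, and $\mathrm{Lin}(G)$ the group of linear characters of $G$. The *level* of a character $\chi$ is $\mathrm{lev}(\chi)=\nu(n)$, where $n$ is the conductor of $\mathbb Q(\chi)$.

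In the following conjectures, $\chi\in\mathrm{Irr}(G)$ has level $a$, and $K$ is an abelian number field of conductor $p^am$ with $p\nmid m$.

- **(C1)** [HS, Conjecture A]. If $\chi$ has height zero and defect group $D$, and $a\ge2$, then $\mathrm{lev}(\chi_{N_G(D)})=a$.
- **(C2)** [NT, Conjecture C]. If $p\nmid\chi(1)$, $P\in\mathrm{Syl}_p(G)$ and $a\ge1$, then $\mathbb Q_p(\chi_P)=\mathbb Q_{p^a}$.
- **(C3)** [NT, Conjecture B3]. $K$ is the field of values of an irreducible character of $p'$-degree if and only if $p\nmid[\mathbb Q_{p^a}:\mathbb Q_{p^a}\cap K]$.
- **(C4)** [NRTV, Conjecture D]. $K$ is the field of values of a height zero character if and only if $p\nmid[\mathbb Q_{p^am}:\mathbb Q_mK]$.
- **(C5)** [HNT, Conjecture B]. If $a\ge1$, then $[\mathbb Q_{p^a}(\chi):\mathbb Q_p(\chi)]$ divides $\chi(1)$.

**Previous results.** Conjectures (C1), (C2) and (C5) were open for every prime.

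Hung and Schaeffer Fry [HS] proved (C1) for cyclic defect groups, for prime degree different from $p$, and for some quasisimple groups; see also [Li]. Conjecture (C2) was known for $p$-solvable groups (Isaacs and Navarro; see [HS, §4]), for quasisimple groups when $p=2$ [NT], for prime degree [HS], and for finite reductive groups in defining characteristic [H].

The "if" parts of (C3) and (C4), and both conjectures for $p=2$, are proved in [NT] and [NRTV]. Conjecture (C5) was known for $p$-solvable, alternating, and many linear and unitary groups [HNT]. A Sylow version of it holds for $p$-solvable groups [ZL].

**New results.**

**Theorem A.** *Let $\chi\in\mathrm{Irr}(G)$ have height zero, defect group $D$ and level $a\ge2$. Let $y\in C_G(D)$ be a $p'$-element, and put $\chi_y(u)=\chi(uy)$ for $u\in D$. Then*
$$\sum_{\lambda\in\mathrm{Lin}(D),\ o(\lambda)=p^a}[\chi_y,\lambda]\equiv\chi(y)\pmod{\mathfrak p}.$$
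*Moreover, $y$ can be chosen with $\chi(y)\notin\mathfrak p$.*

**Corollary B.** *Conjectures (C1)–(C4) hold for all primes. In (C1), the level is already attained on a subgroup $D\times\langle y\rangle$, and $p^a$ divides the exponent of $D/D'$.*

*Proof.* The "if" parts of (C3) and (C4) are known, and the other assertions are trivial for $a\le1$. Let $a\ge2$ and choose $y$ with $\chi(y)\notin\mathfrak p$. By Theorem A, a $p$-group of Galois automorphisms that fixes $\chi_y$ and its coefficients $[\chi_y,\lambda]$ fixes some $\lambda$ of order $p^a$. Hence it fixes $\mathbb Q_{p^a}$.

The coefficients lie in $\mathbb Q_{o(y)}$, so taking automorphisms that fix all $p'$-roots of unity gives (C1) and (C4). If $p\nmid\chi(1)$, take $y=1$. The coefficients are then integers, so $\mathbb Q_{p^a}\subseteq\mathbb Q_p(\chi_P)$. The reverse inclusion is clear. This gives (C2), which implies (C3). ∎

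**Theorem C.** *Conjecture (C5) holds for every odd prime $p$.*

Combined with [HNT, Theorem A], this shows for odd $p$ that $K=\mathbb Q(\chi)$ for some irreducible $\chi$ with $\nu(\chi(1))=b$ if and only if $\nu([K\mathbb Q_{p^a}:K])\le b$. We do not prove (C5) for $p=2$.

The proofs use the classification of finite simple groups. For finitely many simple groups they use the Atlas and a character table computation from [HS], stated as (T) in Section 4.

The map $\Phi$ below refines an invariant of Isaacs and Navarro. Working modulo induced characters is in the spirit of Evseev [Ev]. Treating field automorphisms by restriction of scalars is an idea of Digne [Di] and Ruhstorfer [Ru].

## 2. An invariant of height zero characters

Fix $e\ge1$. Let $\Gamma=\Gamma_e$ be the pro-$p$ group of automorphisms of $\mathbb Q^{\mathrm{ab}}$ fixing $\mathbb Q_{p^e}$ and all $p'$-roots of unity. Let $\sigma_e\in\Gamma$ raise $p$-power roots of unity to the power $1+p^e$. Call a class function *fixed* if $\Gamma$ fixes it, and *moved* otherwise. A character is fixed exactly when its level is at most $e$.

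Let $\mathcal O$ be a sufficiently large complete discrete valuation ring at $\mathfrak p$, with algebraically closed residue field $\mathbb F$. "Unit" means unit of $\mathcal O$.

For a $p$-group $Q$, let $R(Q)$ be the span of $\mathrm{Irr}(Q)$ over the ring generated by the $p'$-roots of unity. Define
$$\Phi:R(Q)\to\mathbb F[\mathrm{Lin}(Q)],\qquad \Phi(\alpha)=\sum_{\lambda\in\mathrm{Lin}(Q)}[\alpha,\lambda]\,\lambda^{p^e}.$$
Let $\Phi_1(\alpha)\in\mathbb F$ be the coefficient of the trivial character in $\Phi(\alpha)$.

**Lemma 2.1.** *$\Phi$ is a ring homomorphism that kills all characters induced from proper subgroups. If $\alpha$ is fixed, then $\Phi(\alpha)=\alpha(1)\cdot1$.*

*Proof.* Let $\beta$ be a character of a maximal subgroup $Q_0$. Both $[\beta^Q,\lambda]$ and $\lambda^{p^e}$ are constant on the cosets of $\mathrm{Lin}(Q/Q_0)$, so $\Phi(\beta^Q)=0$. The induced characters span an ideal containing all nonlinear irreducible characters. Hence $\Phi$ is multiplicative.

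Let $\alpha$ be fixed and $\kappa\ne1$. All $\lambda$ with $\lambda^{p^e}=\kappa$ have the same order $p^j$, with $j>e$. The element $\sigma_{j-1}\in\Gamma$ permutes them in orbits of length $p$ and preserves $[\alpha,\lambda]$. So $\kappa$ has coefficient zero. Finally, the coefficients of $\Phi(\alpha)$ sum to $\alpha(1)$. ∎

For $\chi\in\mathrm{Irr}(G)$ put $d(\chi)=\nu(|G|/\chi(1))$. For a $p$-subgroup $Q$ and $z\in(\mathcal OG)^Q$, put $\chi_z(u)=\chi(uz)$ for $u\in Q$. If $z$ is an idempotent, then $\chi_z$ is a character of $Q$ or zero. If $y\in C_G(Q)$ is a $p'$-element, expanding $y$ in the idempotents of $\mathcal O\langle y\rangle$ shows that $\chi_y\in R(Q)$.

A *frame* for $\chi$ is a pair $(D,y)$, where $D\le G$ has order $p^{d(\chi)}$, $y\in C_G(D)$ is a $p'$-element, and $\chi(y)$ is a unit.

**Lemma 2.2.**

(a) *If $z\in(\mathcal OG)^Q$ and $\chi(z)$ is a unit, then $|Q|\le p^{d(\chi)}$. If equality holds, then $\chi$ has height zero and $Q$ is a defect group.*

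(b) *If $\chi$ has height zero, then every defect group belongs to a frame.*

(c) *If $\chi$ has height zero, there is $\varphi(\chi)\in\mathbb F$ such that*
$$\Phi_1(\chi_z)=\varphi(\chi)\chi(z)$$
*whenever $|Q|=p^{d(\chi)}$ and $z\in(\mathcal OG)^Q$ is an idempotent or a $p'$-element of $G$.*

*Proof.* Let $b$ be the block idempotent of $\chi$ and $\omega_\chi$ its central character.

(a) We have $\omega_\chi(\mathrm{Tr}_Q^G(z))=|G:Q|\chi(z)/\chi(1)\in\mathcal O$, which gives the inequality. If equality holds, $\mathrm{Tr}_Q^G(zb)$ is invertible in $Z(\mathcal OGb)$, so $Q$ contains a defect group. Defect groups have order at least $p^{d(\chi)}$.

(b) Take $y$ in a defect class of $b$ [Na, Chapter 4].

(c) By linearity, we may assume that $z$ is a primitive idempotent of $(\mathcal OGb)^Q$. If $\mathrm{Br}_Q(z)=0$, then $\chi_z$ is induced from a proper subgroup, by Puig's form of Green's theorem [Th, §23]. Both sides then vanish. Otherwise $Q$ is a defect group and $z$ is a source idempotent. All such pairs are conjugate [Th, §18], so $\Phi_1(\chi_z)$ and $\chi(z)$ do not depend on the pair. By (b), this common value $\chi(z)$ is a unit. ∎

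We use the following facts without comment.

- Height zero passes to constituents of restrictions to normal subgroups (Murai; see [NRTV, Theorem 3.1]).
- It passes to extensions from normal subgroups, by [Na, Theorem 9.26].
- It passes to inflations to central extensions, since frames lift.
- If an inflation of $\chi$ has height zero, its frames map onto frames for $\chi$, by (a). So $\chi$ has height zero and the same value of $\varphi$.

Say that $\chi\in\mathrm{Irr}(G)$ *comes from* $\psi\in\mathrm{Irr}(M)$ if $d(\chi)=d(\psi)$ and $\chi=\sum\pm X_l\otimes_M\psi$, where the $X_l$ are $p$-permutation $(\mathcal OG,\mathcal OM)$-bimodules that are projective on each side. For example, an irreducible induced character $\psi^G$ comes from $\psi$.

**Lemma 2.3.** *If $\chi$ comes from $\psi$, then $\mathrm{lev}(\chi)\le\mathrm{lev}(\psi)$. If moreover $\chi$ has height zero, then so does $\psi$, and $\varphi(\chi)=\varphi(\psi)$.*

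*Proof.* Characters of $p$-permutation modules have level $0$, which gives the first claim.

Let $D$ be a defect group and $i$ a source idempotent for $\chi$. Each indecomposable summand of the $(\mathcal OD,\mathcal OM)$-bimodule $iX_l$ has trivial source. Its vertex is the graph of an injective homomorphism $f:Q\to M$ with $Q\le D$. By Green's indecomposability theorem, the summand is $\mathcal OD\otimes_{\mathcal OQ}{}_f(j\mathcal OM)$ for an idempotent $j\in(\mathcal OM)^{f(Q)}$.

Hence, modulo characters induced from proper subgroups,
$$\chi_i\equiv\sum\pm\,\psi_j\circ f,$$
where now each $f$ embeds $D$ in $M$. Since $\chi(i)$ is a unit, some $\psi(j)$ is a unit. So $\psi$ has height zero by Lemma 2.2(a). By Lemma 2.2(c),
$$\Phi_1(\chi_i)=\varphi(\psi)\sum\pm\psi(j)=\varphi(\psi)\chi(i).\qquad∎$$

## 3. Groups of Lie type

In this section $\mathbf G$ is a simple, simply connected algebraic group in characteristic $r\ne p$, $F$ is a Steinberg endomorphism, and $N=\mathbf G^F$ is quasisimple. Let $\theta\in\mathrm{Irr}(N)$ lie in the rational Lusztig series $\mathcal E(N,s)$, where $s$ belongs to the adjoint dual group $\mathbf G^*$. Write $C(s)$ for its centralizer in $\mathbf G^*$, and put $t=s_{p'}$. We refer to [DM] and [CE] for the general theory.

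The semisimple classes of $\mathbf G^*$ are represented by points of the closed fundamental alcove [Bo]. Its vertices are the points $\varpi_j/n_j$, where the $n_j$ are the marks of the extended Dynkin diagram and $\varpi_0=0$. The automorphism group of that diagram is $\Omega\rtimes\Sigma$, where $\Omega$ is the fundamental group and $\Sigma$ is the group of graph automorphisms.

Call $s$ *rigid* if it is represented by the barycentre of an orbit $J$ of vertices under a subgroup $\Xi\le\Omega\rtimes\Sigma$, such that $|\Xi\cap\Omega|$ divides $|Z(N)|$ and $\Xi/(\Xi\cap\Omega)$ is a $p$-group.

**Proposition 3.1.** *Let $N\trianglelefteq G$ with $G/N$ a $p$-group, and let $\chi\in\mathrm{Irr}(G)$ extend $\theta$. Suppose $s$ is not rigid. Then there are $M\le G$ and $\psi\in\mathrm{Irr}(M)$ such that, with $L=M\cap N$:*

(a) *$G=NM$, $Z(N)\le L<N$, and $\chi(1)=|N:L|_{r'}\psi(1)$;*

(b) *$\chi$ comes from $\psi$;*

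(c) *if a Galois automorphism $\tau$ fixes $\chi$, then $\tau^{|N:L|}$ fixes $\psi$.*

*Proof.* **Making the automorphisms algebraic.** Let $F_0$ be the standard Frobenius map over $\mathbb F_r$, or its square root when the exceptional isogeny exists. Write $F=\gamma F_0^f$ with $\gamma\in\Sigma$. Put
$$\mathbf H=\{(g_i)_{i\in\mathbb Z}:g_i\in\mathbf G,\ g_{i+f}=\gamma^{-1}(g_i)\}\cong\mathbf G^f.$$
Let $T$ be the shift $(g_i)\mapsto(g_{i+1})$, and put $F'=T^{-1}F_0$. The map $g\mapsto(F_0^i(g))$ identifies $N$ with $\mathbf H^{F'}$, compatibly with Lusztig series [Di]. On $N$, the shift acts as $F_0$.

The group $E=\langle C_\Sigma(\gamma),T\rangle$ is a finite group of pinned automorphisms of $\mathbf H$ commuting with $F'$. By [GLS, Theorem 2.5.1], $\mathrm{Aut}(N)=\mathbf H_{\rm ad}^{F'}\rtimes E$. So $G$ acts algebraically on $\mathbf H$, commuting with $F'$. Let $A$ be its image in $E$. This is a $p$-group.

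**The stabilizer of the series.** Let $X$ and $W$ be the character lattice and Weyl group of the pinned torus of $\mathbf H$. Rational series correspond to $W$-classes of pairs $(s,W^\circ(s)wF')$. Here $s$ lies in the dual torus and is fixed by $wF'$, and $W^\circ(s)$ is the Weyl group of its connected centralizer.

Let $\mathcal W\le W\rtimes A$ be the stabilizer of a pair labelling $\theta$. Diagonal automorphisms preserve rational series and $\theta$ is $G$-invariant, so $\mathcal W$ maps onto $A$. Also $wF'$ normalizes $\mathcal W$, and
$$(\mathcal W\cap W)/W^\circ(s)\cong(C(s)/C^\circ(s))^F,$$
a group whose order divides $|Z(N)|$. Let $V$ be the fixed space of $\mathcal W$ in $X\otimes\mathbb R$.

We claim $V\ne0$. Suppose not, and let $\mathcal W_0$ be the stabilizer in $\mathcal W$ of the zeroth factor of $\mathbf H$. It fixes no nonzero vector in the character space of that factor, since the orbit sum of such a vector would lie in $V$. It fixes the zeroth component $s_0$ of $s$, which is the label of $\theta$ for $\mathbf G$.

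Move $s_0$ into the alcove. Then $\mathcal W_0$ acts on this factor as $W^\circ(s_0)\rtimes\Xi$, where $\Xi\le\Omega\rtimes\Sigma$ fixes the chosen point and satisfies the order conditions in the definition of rigidity. The fixed space of $W^\circ(s_0)$ is the direction of the face containing that point in its interior. So $\Xi$ is transitive on the vertices of the face, and the point is its barycentre. Thus $s$ is rigid, a contradiction.

**The Levi subgroup.** Choose $v\in V$ whose stabilizer in $W\rtimes A$ is the pointwise stabilizer of $V$. After conjugating by $W$, we may assume $v$ is dominant. The stabilizer maps onto $A$, and $A$ preserves the dominant chamber. So the stabilizer is $W_I\rtimes A$ for a proper $A$-stable set $I$ of simple roots. It is normalized by $wF'$.

Choose $w_1\in W_Iw$ such that $w_1F'$ permutes the rays spanned by $I$. Since $A$ is the stabilizer of $I$ in $W_I\rtimes A$, the element $w_1F'$ normalizes $A$, and hence centralizes it. So $A$ fixes $w_1$ and its Tits lift $\dot w_1$.

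Choose $x\in\mathbf H$ with $x^{-1}F'(x)=\dot w_1$. Let $\mathbf P=\mathbf{LU}$ be the conjugate by $x$ of the standard parabolic subgroup of type $I$, with its standard Levi decomposition. Then $\mathbf L$ is $F'$-stable. Put $M=N_G(\mathbf L,\mathbf P)$, so that $L=\mathbf L^{F'}$.

For $a\in A$, the element $xa(x)^{-1}$ lies in $N$, and $\mathrm{ad}(xa(x)^{-1})\circ a$ stabilizes $(\mathbf L,\mathbf P)$. Modulo inner automorphisms, diagonal automorphisms are induced by elements of $\mathbf L$. Hence $G=NM$. Since $A\le W_I\mathcal W$, the group $M$ stabilizes the series $\mathcal E(L,s)$ defined by our pair.

**The bimodule.** Let $Y=\{h\mathbf U:h^{-1}F'(h)\in\mathbf U F'(\mathbf U)\}$ be the Deligne–Lusztig variety. Since $\mathcal W\cap W\le W_I$, the dual of $\mathbf L$ contains the connected centralizer of $s$ and the rational points of its full centralizer. Under this hypothesis, $\pm R_{\mathbf L}^{\mathbf H}$ is a bijection $\mathcal E(L,s)\to\mathcal E(N,s)$ [CE, Theorem 8.27]. Moreover, the part of $H_c^*(Y)$ belonging to $\mathcal E(L,s)$ lies in a single degree ([BR, §11], [BDR, §7]).

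Let $\psi_0\in\mathcal E(L,s)$ correspond to $\theta$. It is $M$-invariant. The group
$$\Delta=\{(g,m)\in G\times M:gN=mN\}$$
acts on $Y$ by $(g,m)\cdot h\mathbf U=gm^{-1}\cdot m(h)\mathbf U$. The $\overline{\psi_0}$-isotypic part of $H_c^*(Y)$ affords an extension of $\theta\times\overline{\psi_0}$ from $N\times L$ to $\Delta$. By Gallagher's theorem, this extension is $(g,m)\mapsto\chi(g)\overline{\psi(m)}$ for an extension $\psi$ of $\psi_0$ to $M$. Thus
$$\chi=\pm\sum_l(-1)^l\,\mathrm{Ind}_\Delta^{G\times M}H_c^l(Y)\otimes_M\psi.\tag{1}$$
The degree formula for Lusztig induction gives (a).

By Rickard [Ri], the cohomology of $Y$ over $\mathcal O$ is computed by a bounded complex of summands of permutation $\Delta$-modules, whose point stabilizers are stabilizers of points of $Y$. These stabilizers meet $N\times1$ in $r$-groups and $1\times L$ trivially. So the induced bimodules are projective on each side. This proves (b).

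For (c), suppose $\tau$ acts on the relevant roots of unity as the $k$-th power. Some $n\in W$ carries our pair to $(s^k,W^\circ(s)wF')$. Both pairs have stabilizer $\mathcal W$, so $n$ normalizes $W_I$ and the coset $W_IwF'$. It therefore defines an element of $N_N(\mathbf L)/L$, and $n^{|N:L|}\in W_I$.

So $\tau'=\tau^{|N:L|}$ stabilizes $\mathcal E(L,s)$. Lefschetz numbers are integers, so $\tau'$ fixes $\psi_0$. Write $\psi^{\tau'}=\psi\delta$ with $\delta\in\mathrm{Lin}(M/L)=\mathrm{Lin}(G/N)$. Then (1) gives $\chi=\chi^{\tau'}=\chi\delta$, and so $\delta=1$. ∎

For rigid $s$ we need five known facts. Write $\mathrm{SL}_n^\epsilon(q)$ for $\mathrm{SL}_n(q)$ if $\epsilon=1$ and for $\mathrm{SU}_n(q)$ if $\epsilon=-1$.

**(L1)** The number $|\mathbf G^{*F}:C(s)^F|_{r'}$ divides $\theta(1)$, and it is the degree of the semisimple characters in the series. Suppose that every block in $\mathcal E_p(N,t)$ contains a semisimple character labelled by $t$. If $\theta$ has height zero, it follows that $p\nmid|C(t)^F:C(s)^F|$.

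This hypothesis holds for $\mathrm{SL}_n^\epsilon(q)$ when $p\mid q-\epsilon$, because the corresponding series of $\mathrm{GL}_n^\epsilon(q)$ is a single block ([FS], [CE, Theorem 21.14]). It also holds for $p=2$ in type $E_7$ when $t$ is isolated of order $3$, where the series is a single block [KM].

**(L2)** For Frobenius maps, unipotent characters of classical type are rational. For a simple algebraic group of exceptional type, their fields are $\mathbb Q$, $\mathbb Q_3$, $\mathbb Q_5$, $\mathbb Q_4$ or $\mathbb Q(\sqrt{\pm q})$. The last two occur only in types $F_4,E_7,E_8$ [Ge].

**(L3)** For connected centre and a Frobenius map, Jordan decomposition can be chosen so that $\chi_{s,\psi}^\tau=\chi_{s^k,\psi^\tau}$ when $\tau$ acts as the $k$-th power, and $\chi_{sz,\psi}=\chi_{s,\psi}\hat z$ for central $z$ [SV].

Consequently $\mathrm{lev}(\theta)\le1$ if $s_p^p=1$, $p\nmid|C(s):C^\circ(s)|$, and the unipotent characters of $C^\circ(s)^F$ have level at most $1$. Indeed, let $\tilde\theta$ lie over $\theta$ in a regular embedding. The two formulas show that $\Gamma_1$ fixes $\tilde\theta_N$. Its constituents are conjugate and their number is prime to $p$, so $\Gamma_1$ fixes each of them.

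**(L4)** For $p=2$ and a Frobenius map, nonprincipal unipotent blocks of positive defect occur only in types $E_7$ and $E_8$. In type $E_7$ their defect groups are dihedral or generalized quaternion. In type $E_8$ there are two, labelled by the two nonreal cuspidal unipotent characters of a Levi subgroup of type $E_6$, and they are complex conjugate ([En], [CE, Theorem 21.14]). Height zero characters of $2$-blocks with dihedral, semidihedral or generalized quaternion defect groups are $2$-rational [Br, Ol].

**(L5)** Let $S$ be a simple group of Lie type other than the Tits group. Suppose $S$ has characteristic $2$, or has odd characteristic and is not of type $A$ or $E_6$. Then its Sylow $2$-subgroups have elementary abelian abelianization. Hence the odd-degree irreducible characters of its covering groups are $2$-rational [ILNT, Proposition 4.3 and Theorem D].

**Lemma 3.2.** *Suppose $\mathbf G$ has type $A$, or $p$ is odd and $(\mathbf G,p)\ne(E_7,3),(E_8,3)$. Then $\mathrm{lev}(\theta)\le\max(1,\nu(o(s)))$.*

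*Proof.* Let $g\in N$ and $u=g_p$. If $u^p=1$, then $\theta(g)$ has level at most $1$.

Otherwise we claim that the connected group $\mathbf K=C_{\mathbf G}(u)$ is a Levi subgroup. This holds if $\mathbf K$ lies in a Levi subgroup for which $p$ is good [CE, Proposition 13.16]. By hypothesis, $p$ is good for all proper Levi subgroups. The remaining possibility is that $p$ is bad and $u$ is isolated. Then $u$ is central, or $\mathbf K$ has type $A_2$, $A_2^2$, $A_2^3$ or $A_4^2$ in $G_2$, $F_4$, $E_6$ or $E_8$ respectively. In each case $u^p=1$, which proves the claim.

The character formula for Lusztig restriction now gives $\theta(g)=({}^*R_{\mathbf K}^{\mathbf G}\theta)(g)$ [DM, Chapter 12]. Each constituent $\psi$ of ${}^*R_{\mathbf K}^{\mathbf G}\theta$ is labelled by a conjugate of $s$. So its central character $\omega$ has order dividing $o(s)$, and $\psi(g)=\omega(u)\psi(g_{p'})$. ∎

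**Proposition 3.3.** *Let $s$ be rigid.*

(a) *If $\theta$ has height zero, then $\mathrm{lev}(\theta)\le1$.*

(b) *If $p$ is odd, then $\mathrm{lev}(\theta)\le\max(1,\nu(\theta(1)))$.*

*Proof.* **Type $A$.** Let $N=\mathrm{SL}_n^\epsilon(q)$, $x=\epsilon q$ and $m=|J|$. The eigenvalues of a lift of $s$ to $\mathrm{GL}^\epsilon_n(q)$ form a coset $\Lambda$ of the $m$-th roots of unity, so $o(s)=m$. Their multiplicities are the gaps between consecutive elements of $J\subseteq\mathbb Z/n$. For odd $p$ these gaps are equal, and $m\mid x-1$. For $p=2$ they are equal or alternate between two values, and $m\mid2(x-1)$.

By Lemma 3.2 we may assume $p^2\mid m$. Then $p\mid x-1$. By (L1) and Lemma 3.2, it suffices to show that $|C(t)^F:C(s)^F|$ is divisible by $m_p$ when $p$ is odd, and is even when $p=2$.

Write $\Lambda=\Lambda_p\times\Lambda_{p'}$. Multiplicities depend only on the first coordinate. The map $\zeta\mapsto\zeta^x$ permutes $\Lambda_{p'}$ in cycles of one $p'$-length. On $\Lambda_p$ it induces a permutation $\pi$ of $p$-power order, with $c$ cycles, say. Put $h=|C^\circ(t)^F:C^\circ(s)^F|$. We use three observations.

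1. The group $C(s)/C^\circ(s)$ acts faithfully on $\Lambda$ by translations, so its order divides $m$.
2. Counting the factors $x-1$ in the order formulas for general linear and unitary groups shows that $p^{m_p-c}$ divides $h$.
3. If a permutation $\rho$ of $\Lambda_p$ preserves multiplicities and commutes with $\pi$, then $(\rho,1)$ is induced by an element of $C^\circ(t)^F$ normalizing $C^\circ(s)$. This follows from the Lang–Steinberg theorem.

Let $p$ be odd. Then $\pi$ is a translation. If $\pi=1$, then $m_p!$ divides $h$ by (3). Otherwise $c\le m_p/p$ and we apply (2). In both cases $m_p^2\mid h$, because $m_p\ge p^2$. By (1) we are done.

Let $p=2$. If $c=1$, then $2^{m_2-1}>m_2$, so (1) and (2) suffice. Otherwise (3) applies to a nontrivial $2$-element $\rho$ with a fixed point: take one cycle of $\pi$ if $\pi\ne1$, and a transposition $(\zeta,-\zeta)$ if $\pi=1$. This permutation is not conjugate to a translation. So $C(s)^F$ contains no Sylow $2$-subgroup of $N_{C(t)^F}(C^\circ(s))$, and its index in $C(t)^F$ is even.

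**Other types.** The order of $s$ divides $n_j|J|$, where $j\in J$. The extended diagrams show that $n_j|J|\le6$. For odd $p$ we therefore have $s_p^p=1$. So $\mathrm{lev}(\theta)\le1$ by Lemma 3.2, or by (L2) and (L3) in types $E_7$ and $E_8$.

Now let $p=2$ and let $\theta$ have height zero. The Sylow $2$-subgroups of ${}^2G_2(q)$ have exponent $2$, so we may assume that $F$ is a Frobenius map.

Suppose first that $t\ne1$. Then $\mathbf G$ is exceptional, $o(s)\in\{3,5,6\}$, and $C^\circ(s)$ has no factor $F_4$, $E_7$ or $E_8$. So (L3) applies unless $\mathbf G$ has type $E_7$ and $o(s)=6$.

In that case $C^\circ(s)$ has type $A_2^3T_1$ and index $2$ in $C(s)$, and $t$ is isolated with centralizer of type $A_5A_2$. Therefore $|C(t)^F:C^\circ(s)^F|$ equals
$$|\mathrm{GL}_6^\epsilon(q)|/|\mathrm{GL}_3^\epsilon(q)|^2\quad\text{or}\quad|\mathrm{GL}_6^\epsilon(q)|/|\mathrm{GL}_3(q^2)|.$$
Both numbers are divisible by $4$, which contradicts (L1).

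Suppose next that $t=1$, so that the block of $\theta$ is unipotent. If it is principal, then $\theta(1)$ is odd, and (L5) leaves only type $E_6$. There (L3) applies if $s^2=1$. If $o(s)=4$, then $|J|=2$, so the class of $s$ is stable under the graph automorphism. That automorphism acts as $-1$ modulo the Weyl group, and $C(s)$ is connected. So $s$ is conjugate to $s^{-1}\ne s$ in $\mathbf G^{*F}$. Its class then has even size, which contradicts (L1).

For nonprincipal blocks, (L4) leaves only type $E_8$. Suppose $\theta$ is not $2$-rational. If $o(s)=4$, then $C(s)$ has type $A_7A_1$ or $D_5A_3$, and $\mathbb Q(\theta)=\mathbb Q_4$ by (L3). If $s^2=1$, then $\mathbb Q(\theta)$ is quadratic by (L2) and (L3). In both cases $\Gamma_1$ is transitive on the Galois conjugates of $\theta$. Since $\Gamma_1$ fixes every block, the block of $\theta$ is real. This contradicts (L4). ∎

## 4. Proof of Theorem A

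**Theorem 4.1.** *If $\chi$ has height zero and is moved, then $\varphi(\chi)=0$.*

This implies Theorem A. For $e=a$, Lemma 2.1 gives $\Phi_1(\chi_y)=\chi(y)$. For $e=a-1$, Theorem 4.1 gives $\Phi_1(\chi_y)=0$. The difference is the required congruence, and Lemma 2.2(b) supplies $y$.

Let $c(G)$ be the product of the orders of the nonabelian composition factors of $G$. Suppose $(G,\chi)$ is a counterexample to Theorem 4.1 with $(\chi(1),c(G))$ lexicographically minimal. Inflation to a central extension preserves this property.

We will also *adjoin roots*. Given $\kappa\in\mathrm{Lin}(H/K)$, form the central extension
$$\{(h,z)\in H\times\mathbb C^\times:z^{p^e}=\kappa(h)\}.$$
It contains $K=K\times1$ as a normal subgroup. Its linear character $\mu(h,z)=z$ is trivial on $K$ and satisfies $\mu^{p^e}=\kappa$.

**Step 1.** *Let $K\trianglelefteq H$ and $\alpha\in\mathrm{Irr}(H)$, with $\alpha_K$ irreducible and moved, and $\alpha(1)<\chi(1)$. Let $(D,y)$ be a frame for $\alpha$ with $H=KD\langle y\rangle$. Then every $\kappa$ in the support of $\Phi(\alpha_y)$ is nontrivial on $D\cap K$.*

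If $\kappa$ is trivial on $D\cap K$, extend it to a linear character of $H/K$ trivial on $y$, and adjoin a root $\mu$. The character $\alpha\mu^{-1}$ extends $\alpha_K$, so it is moved. The frame lifts to a frame for it. By minimality $\Phi_1(\alpha_y\mu^{-1})=0$, and this is the coefficient of $\kappa$ in $\Phi(\alpha_y)$.

**Step 2.** *If $N\trianglelefteq G$ and $\chi_N$ is a multiple of a nonlinear $\theta\in\mathrm{Irr}(N)$, then $\theta$ is moved and $\chi_N=\theta$.*

After passing to a central extension, we have $\chi=\alpha\beta$, where $\alpha$ extends $\theta$ and $\beta\in\mathrm{Irr}(G/N)$. Let $(D,y)$ be a frame for $\chi$. Both $\alpha(y)$ and $\beta(y)$ are units. Lemma 2.2(a), applied to $\alpha_{N\langle y\rangle}$ and to $\beta$, gives
$$|D\cap N|\le p^{d(\theta)},\qquad|DN/N|\le p^{d(\beta)}.$$
Since $d(\chi)=d(\theta)+d(\beta)$, both are equalities. So $(DN/N,yN)$ is a frame for $\beta$, and $(D,y)$ is a frame for $\alpha_{ND\langle y\rangle}$. Also
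$$\Phi(\chi_y)=\Phi(\alpha_y)\Phi(\beta_y).\tag{2}$$

Suppose $\theta$ is fixed. For $\tau\in\Gamma$ write $\alpha^\tau=\alpha\delta_\tau$ with $\delta_\tau\in\mathrm{Lin}(G/N)$. Each $\delta_\tau$ has $p$-power order, since $\Gamma$ is pro-$p$ and fixes $p'$-roots of unity. Adjoin a root $\mu$ of $\delta_{\sigma_e}$ and replace $(\alpha,\beta)$ by $(\alpha\mu^{-1},\beta\mu)$. We may thus assume $\delta_{\sigma_e}=1$.

The group $\Gamma$ acts on $\mathrm{Lin}(D)$ by $\lambda\mapsto\lambda^\tau\delta_\tau^{-1}$, preserving $[\alpha_y,\lambda]$. These coefficients sum to a unit, so some $\lambda$ is a fixed point. Taking $\tau=\sigma_e$ gives $\lambda^{p^e}=1$. Hence every $\delta_\tau$ is trivial on $D$, and $\alpha_y$ is fixed.

Moreover $\chi\delta_\tau=\chi$, because $\chi(g)=0$ unless $g_p$ is conjugate into $D$. Since $\chi$ is moved, $\beta$ must be moved. By minimality $\Phi_1(\beta_y)=0$. Now (2) and Lemma 2.1 give $\Phi_1(\chi_y)=\alpha(y)\Phi_1(\beta_y)=0$, a contradiction.

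So $\theta$ is moved. The support of $\Phi(\beta_y)$ consists of characters trivial on $D\cap N$. If $\theta(1)<\chi(1)$, then Step 1 and (2) again give $\Phi_1(\chi_y)=0$.

**Step 3.** *We may assume $G=N\rtimes P$, where $N=N_1\times\dots\times N_n$, the $N_i$ are universal covers of nonabelian simple groups, the $p$-group $P$ permutes them transitively, and $\theta=\chi_N$ is irreducible and moved.*

We may assume $\chi$ is faithful. By Lemma 2.3 it is primitive. Its central character is fixed: otherwise all linear constituents of $\chi_y$ have order greater than $p^e$, and $\Phi_1(\chi_y)=0$. In particular $\chi$ is nonlinear.

Let $N$ be minimal among the noncentral normal subgroups. It is nonabelian by primitivity, so $\theta=\chi_N$ is irreducible and moved by Step 2. If $N'<N$, then $N$ has class $2$ and $\theta$ vanishes outside $Z(N)\le Z(G)$. Then $\theta$ is fixed, which is false. Hence $N$ is a central product of quasisimple groups.

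Let $P\in\mathrm{Syl}_p(G)$. The character $\chi_{NP}$ has height zero, and its frames are frames for $\chi$. So it is again a minimal counterexample. Inflate it to $(N_1\times\dots\times N_n)\rtimes P$, where the $N_i$ are the universal covers of the components. The inflation extends a height zero character, so it has height zero. Step 2, applied to the product of the factors in one $P$-orbit, shows that $P$ is transitive.

**Step 4.** *$n=1$.*

Suppose $n>1$. Write $\theta=\theta_1\times\dots\times\theta_n$, and put $P_1=N_P(N_1)$, $H=NP_1$ and $K=N_2\cdots N_n$.

The character $\theta_1$ extends to $N_1\rtimes\tilde P_1$, where $\tilde P_1$ is a Schur cover of $P_1$. Embed $P$ in $P_1\wr S_n$ in the standard way, and replace it by its preimage in $\tilde P_1\wr S_n$. We may thus assume that $\theta_1$ extends to $\alpha\in\mathrm{Irr}(H/K)$. The tensor-induced character $\alpha^{\otimes G}$ extends $\theta$, so
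$$\chi=\mu\cdot\alpha^{\otimes G}\quad\text{with }\mu\in\mathrm{Lin}(G/N).\tag{3}$$

Let $(D,y)$ be a frame for $\chi$, and put $D_1=D\cap H$. Then $y\in N$. By Lemma 2.2(a), $G=ND$ and $D\cap N$ is a Sylow $p$-subgroup of $C_N(y)$. Hence $D\cap N=\prod_i(D\cap N_i)$, and $(D_1K/K,yK)$ is a frame for $\alpha$. Write $\Phi(\alpha_y)=\sum a_\kappa\kappa$ on $D_1$. Each $\kappa$ with $a_\kappa\ne0$ is trivial on $D\cap K$. By Step 1 it is nontrivial on $D\cap N_1$.

A module affording $\alpha$ is a direct sum of lines permuted by $D_1$ and stabilized by $y$. Their tensor products are lines permuted by $D$. The $D$-stable ones correspond bijectively to the original $D_1$-stable lines. If such an original line affords $\lambda\times\eta$ on $D_1\times\langle y\rangle$, the corresponding line affords $(\lambda\circ\mathrm{Ver})\times\eta^n$, where $\mathrm{Ver}:D\to D_1/D_1'$ is the transfer. The other orbits contribute induced characters. Since $n$ is a power of $p$,
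$$\Phi(\chi_y)=\mu^{p^e}\sum_\kappa a_\kappa^n\,(\kappa\circ\mathrm{Ver}).$$
If $a_\kappa\ne0$ and $u\in D\cap N_1$, then $\kappa(\mathrm{Ver}(u))=\kappa(u)$, because the other factors of the transfer lie in $K$. Also $\mu(u)=1$. So no character in this sum is trivial, a contradiction.

**Step 5.** *The block of $\theta$ is not nilpotent.*

Otherwise the block of $\chi$ is nilpotent, as $G/N$ is a $p$-group [Ca]. Let $i$ be a source idempotent. By Puig's theorem [Th, §§50, 52], $\chi_i=\omega\lambda$ with $\omega$ integer-valued and $\lambda\in\mathrm{Lin}(D)$, and the nonzero generalized decomposition numbers of $\chi$ have the form $\pm\lambda(u)$. Since $\chi$ is moved, $\lambda^{p^e}\ne1$. But $\Phi(\chi_i)=\omega(1)\lambda^{p^e}$, so $\varphi(\chi)=0$.

**Step 6.** *Conclusion.*

Put $S=N/Z(N)$. The character $\theta$ has height zero and level at least $2$. By Step 5, its defect group $D_0$ is not central.

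Let $\mathcal L$ be the finite list consisting of the sporadic groups, the Tits group, $A_5,A_6,A_7$, and the groups of Lie type with exceptional Schur multiplier.

*Groups of Lie type outside $\mathcal L$, in characteristic different from $p$.* By Proposition 3.3(a), the label of $\theta$ is not rigid. Proposition 3.1 and Lemma 2.3 give a counterexample $(M,\psi)$ with $\psi(1)\le\chi(1)$ and $c(M)<c(G)$, a contradiction.

*The other groups outside $\mathcal L$.* For odd $p$, all characters of covers of alternating groups, and of groups of Lie type in characteristic $p$, have level at most $1$ [NT, Theorem 6.1].

Let $p=2$. In characteristic $2$, blocks of positive defect have full defect, so (L5) applies. The characters of $A_n$ are $2$-rational. If $\theta$ is faithful on $2.A_n$, then $D_0/Z(N)$ is a Sylow $2$-subgroup of $A_{2w}$ for some $w\ge2$. So $D_0$ contains a quaternion group with centre $Z(N)$, and $Z(N)\le D_0'$. For a frame $(D_0,y)$, the function $\theta_y$ then has no linear constituent. This is impossible, since $\theta(y)$ is a unit.

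*Groups in $\mathcal L$.* We use the following consequence of the computation reported in [HS, proof of Theorem 5.2].

> **(T)** If $S\in\mathcal L$, a height zero character of $N$ with noncentral defect groups has level at most $1$, except possibly when $p=2$ and either $S$ is the Tits group, or $S\in\{L_3(4),U_4(3),\Omega_7(3)\}$ and the character is nontrivial on $O_2(Z(N))$.

Consider the last three groups. Taking determinants shows that $\theta(1)$ is even, so $D_0$ is not a Sylow subgroup. Let bars denote images modulo $O_2(Z(N))$. Choose an involution $z\in Z(\bar D_0)$. Then $\bar D_0$ is a defect group of a block of $C_{\bar N}(z)$. The centralizers below are taken from the Atlas [At].

In $L_3(4)$ and $U_4(3)$, and for class $2C$ of $\Omega_7(3)$, the group $C_S(z)$ has odd index and a self-centralizing normal $2$-subgroup. So all blocks of $C_{\bar N}(z)$ have full defect, which excludes these cases. The same argument shows that an odd cover of $U_4(3)$ has just one block of positive defect over each central character.

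Two classes of $\Omega_7(3)$ remain.

- If $C_S(z)=2.U_4(3).2$, the preceding remark gives $|\bar D_0|\le4$. So $|D_0|\le8$.
- If $C_S(z)=U_4(2).D_8$, the block covers the Steinberg block of $U_4(2)$, so $\bar D_0\cong D_8$. Here $z$ has a two-dimensional $(-1)$-eigenspace and lifts to an element of order $4$. So $D_0$ has order $16$, contains an element of order $8$, and has maximal class.

Thus $D_0$ is elementary abelian, or of maximal class, or one of $C_4$, $C_8$, $C_4\times C_2$. In the first two cases $\theta$ is $2$-rational, by [HS, Lemma 3.1] and (L4). In the third its block is nilpotent. Each case is a contradiction.

Finally let $N$ be the Tits group, $\hat N=\mathrm{Aut}(N)={}^2F_4(2)$, and $U\in\mathrm{Syl}_2(\hat N)$. The Atlas gives the following facts.

- $\theta$ has degree $27$ or $351$ and field $\mathbb Q_4$, so $e=1$. It extends to some $\alpha\in\mathrm{Irr}(\hat N)$.
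- $\hat N$ has sixteen odd-degree irreducible characters, eight of level $0$ and eight of level $2$.
- There is $u\in U\cap N$ of order $16$ with $|C_{\hat N}(u)|=16$ and $\theta(u)=\pm\sqrt{-1}$.

Since $U$ is self-normalizing, the McKay–Navarro theorem for $p=2$ [RS] gives $U/U'\cong C_4\times C_2\times C_2$. Let $\kappa$ be the unique nontrivial square in $\mathrm{Lin}(U)$. As $|C_U(u)|=|U:U'|$, the nonlinear irreducible characters of $U$ vanish at $u$. So an odd number of the linear constituents of $\alpha_U$, counted with multiplicity, take the value $\pm\sqrt{-1}$ at $u$. Hence $\kappa(u)=-1$ and $\Phi(\alpha_U)=\kappa$.

Now $\chi$ is the pullback of $\alpha$ times some $\mu\in\mathrm{Lin}(G/N)$. Choose $D\in\mathrm{Syl}_2(G)$ mapping into $U$. If its image is $U$, then $\Phi(\chi_D)=\mu^2\kappa\ne1$, so $\varphi(\chi)=0$.

Otherwise $G=N\times C_G(N)$, and it suffices to show that $\Phi_1(\theta_{U\cap N})=0$. By Clifford's theorem, each nonlinear constituent of $\alpha_U$ contributes an even number. A linear constituent $\lambda$ contributes exactly when $\lambda^2=1$, since $\kappa(u)=-1$. So $\Phi_1(\theta_{U\cap N})=\Phi_1(\alpha_U)=0$.

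This proves Theorem 4.1 and Theorem A. ∎

## 5. Proof of Theorem C

Let $p$ be odd. Say that $\tau\in\mathrm{Gal}(\mathbb Q^{\rm ab}/\mathbb Q)$ has *depth* $e\ge1$ if it topologically generates a pro-$p$ group and acts on $p$-power roots of unity as some $k\in\mathbb Z_p^\times$ with $\nu(k-1)=e$. Then $\tau^{p^j}$ has depth $e+j$, and $\tau$-invariant linear characters have level at most $e$.

We prove the following statement for $\chi\in\mathrm{Irr}(G)$, where $b=\nu(\chi(1))$:
$$\text{if }\tau\text{ has depth }e\text{ and }\chi^\tau=\chi,\text{ then }\mathrm{lev}(\chi)\le e+b.\tag{4}$$
This suffices. If $[\mathbb Q_{p^a}(\chi):\mathbb Q_p(\chi)]=p^{a-e}>1$, then $\chi$ is fixed by an automorphism of depth $e$, and (4) gives $a-e\le b$.

First note that a $\tau$-invariant, $G$-invariant $\theta\in\mathrm{Irr}(N)$, where $N\trianglelefteq G$, has a $\tau$-invariant extension to a suitable central extension of $G$. Take any extension $\alpha$ to a central extension, and write $\alpha^\tau=\alpha\delta$. After adjoining a root, $\delta_p$ has the form $\mu^\tau\mu^{-1}$. So does $\delta_{p'}$, because a pro-$p$ group has trivial first cohomology with coefficients in a $p'$-group. Now twist $\alpha$ by the inverses of these linear characters.

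We prove (4) for all $\tau$ by induction on $(\chi(1),c(G))$. We may assume that $\chi$ is faithful and nonlinear.

Suppose $\chi$ comes from a character $\psi$ that is earlier in the induction and is fixed by $\tau^{p^j}$, where $j=\nu(\chi(1)/\psi(1))$. Then
$$\mathrm{lev}(\chi)\le\mathrm{lev}(\psi)\le e+j+\nu(\psi(1))=e+b.\tag{5}$$
This applies to a Clifford correspondent $\psi$ in a proper inertia group, since $[\mathbb Q(\psi):\mathbb Q(\chi)]$ divides $\chi(1)/\psi(1)$ (Cram; see [HNT, Lemma 2.1]). So we may assume that $\chi$ is homogeneous on every normal subgroup.

Suppose $\chi_N$ is a multiple of $\theta$ with $1<\theta(1)<\chi(1)$. On a central extension, $\chi=\alpha\beta$ with $\alpha$ a $\tau$-invariant extension of $\theta$. By Gallagher's theorem $\beta$ is $\tau$-invariant too, and induction applies to both factors. So we may assume that $\theta=\chi_N$ is irreducible, where $N$ is a minimal noncentral normal subgroup.

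We claim that
$$(4)\text{ holds if }\mathrm{lev}(\theta)\le\max(e,b).\tag{6}$$
Put $f=\max(e,b)$ and write $\chi^{\sigma_f}=\chi\delta$, where $\delta\in\mathrm{Lin}(G/N)$ has $p$-power order. Since $\tau$ commutes with $\sigma_f$, it fixes $\delta$. So $\delta^{p^e}=1$. The determinant of $\chi$ is $\tau$-invariant, hence $\sigma_f$-invariant, so $\delta^{p^b}=1$. Thus the $p^{\min(e,b)}$-th power of $\sigma_f$ fixes $\chi$. This power topologically generates $\Gamma_{e+b}$, which proves (6).

If $N'<N$, then $\theta$ vanishes outside $Z(N)$ and has level at most $e$. So (6) applies.

Otherwise pass to $(N_1\times\dots\times N_n)\rtimes P$ as in Step 3. This is permitted: an element of $\Gamma_1$ fixing $\chi_{NP}$ multiplies $\chi$ by a linear character of $p$-power order that is trivial on $NP$, and so it fixes $\chi$. By the tensor factorization above, we may assume $P$ is transitive.

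If $n>1$, obtain (3) with $\alpha$ chosen $\tau$-invariant, by enlarging $\tilde P_1$. Then $\mu$ is $\tau$-invariant. By induction, $\mathrm{lev}(\chi)\le\max(e,\mathrm{lev}(\alpha))\le e+b$.

So $N$ is quasisimple. Suppose $\theta$ is a character of a group $\mathbf G^F$ in characteristic different from $p$. If its label is not rigid, use Proposition 3.1 and (5). If it is rigid, use Proposition 3.3(b) and (6). For groups $\mathbf G^F$ in characteristic $p$, and for covers of $A_n$ with $n\ge8$, we have $\mathrm{lev}(\theta)\le1$ [NT, Theorem 6.1], and (6) applies.

It remains to treat $S\in\mathcal L$, where for $S$ of Lie type $\theta$ is nontrivial on the exceptional part of the multiplier. An odd prime divides $|\mathrm{Out}(S)|$ only if it is $3$ and $S$ is one of
$$L_3(4),\quad U_6(2),\quad \Omega_8^+(2),\quad {}^2E_6(2),\quad Sz(8).$$
In these groups, outer automorphisms of order $3$ act without nontrivial fixed points on the exceptional part of the multiplier [GLS, §6.3]. So they do not fix $\theta$.

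Hence $P$ induces inner automorphisms, $G=NC_G(N)$, and $\mathrm{lev}(\chi)\le\max(e,\mathrm{lev}(\theta))$. The Atlas shows that $\mathrm{lev}(\theta)\le2$; only classes of elements of order divisible by $27$ need inspection. If $b=0$, then $\mathrm{lev}(\theta)\le1$ by (T). In both cases $\mathrm{lev}(\theta)\le1+b$, and (4) follows. ∎

## References

- [At] J. H. Conway et al., *Atlas of Finite Groups*, Oxford, 1985.
- [Bo] C. Bonnafé, Quasi-isolated elements in reductive groups, *Comm. Algebra* 33 (2005).
- [BDR] C. Bonnafé, J.-F. Dat, R. Rouquier, Derived categories and Deligne–Lusztig varieties II, *Ann. of Math.* 185 (2017).
- [BR] C. Bonnafé, R. Rouquier, Catégories dérivées et variétés de Deligne–Lusztig, *Publ. Math. IHÉS* 97 (2003).
- [Br] R. Brauer, On 2-blocks with dihedral defect groups, *Symposia Math.* 13 (1974).
- [Ca] M. Cabanes, Extensions of $p$-groups and construction of characters, *Comm. Algebra* 15 (1987).
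- [CE] M. Cabanes, M. Enguehard, *Representation Theory of Finite Reductive Groups*, Cambridge, 2004.
- [Di] F. Digne, Descente de Shintani et restriction des scalaires, *J. London Math. Soc.* 59 (1999).
- [DM] F. Digne, J. Michel, *Representations of Finite Groups of Lie Type*, Cambridge, 1991.
- [En] M. Enguehard, Sur les $l$-blocs unipotents des groupes réductifs finis quand $l$ est mauvais, *J. Algebra* 230 (2000).
- [Ev] A. Evseev, The McKay conjecture and Brauer's induction theorem, *Proc. London Math. Soc.* 106 (2013).
- [FS] P. Fong, B. Srinivasan, The blocks of finite general linear and unitary groups, *Invent. Math.* 69 (1982).
- [Ge] M. Geck, Character values, Schur indices and character sheaves, *Represent. Theory* 7 (2003).
- [GLS] D. Gorenstein, R. Lyons, R. Solomon, *The Classification of the Finite Simple Groups, Number 3*, AMS, 1998.
- [H] N. N. Hung, On the $p$-rationality of Deligne–Lusztig characters, arXiv:2608.17871.
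- [HNT] N. N. Hung, G. Navarro, P. H. Tiep, Primes and the field of values of characters, arXiv:2601.15987.
- [HS] N. N. Hung, A. A. Schaeffer Fry, The $p$-rationality of $p$-height-zero characters, arXiv:2412.05703.
- [ILNT] I. M. Isaacs, M. W. Liebeck, G. Navarro, P. H. Tiep, Fields of values of odd-degree irreducible characters, *Adv. Math.* 354 (2019).
- [KM] R. Kessar, G. Malle, Quasi-isolated blocks and Brauer's height zero conjecture, *Ann. of Math.* 178 (2013).
- [Li] M. Linckelmann, On the $p$-part of the conductor of a generalised character, arXiv:2604.01351.
- [Na] G. Navarro, *Characters and Blocks of Finite Groups*, Cambridge, 1998.
- [NRTV] G. Navarro, L. Ruhstorfer, P. H. Tiep, C. Vallejo, The field of values of the height zero characters, arXiv:2304.12869.
- [NT] G. Navarro, P. H. Tiep, The fields of values of characters of degree not divisible by $p$, *Forum Math. Pi* 9 (2021).
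- [Ol] J. B. Olsson, On 2-blocks with quaternion and quasidihedral defect groups, *J. Algebra* 36 (1975).
- [Ri] J. Rickard, Finite group actions and étale cohomology, *Publ. Math. IHÉS* 80 (1994).
- [Ru] L. Ruhstorfer, Derived equivalences and equivariant Jordan decomposition, arXiv:2010.04468.
- [RS] L. Ruhstorfer, A. A. Schaeffer Fry, The McKay–Navarro conjecture for the prime 2, arXiv:2211.14237.
- [SV] B. Srinivasan, C. R. Vinroot, Galois group action and Jordan decomposition of characters of finite reductive groups with connected center, *J. Algebra* 558 (2020).
- [Th] J. Thévenaz, *$G$-Algebras and Modular Representation Theory*, Oxford, 1995.
- [ZL] Y. Zhou, H. Liu, On character conductors and Sylow $p$-subgroups, arXiv:2611.17993.
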